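# Weyl functions and the exact lifespan of KdV solutions without decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every initial datum in the uniformly local space $H^{-1}_{\rm ul}(\mathbb R)$ we determine the exact lifespan of the Korteweg–de Vries evolution, in a natural class of locally square integrable solutions. It is given by an explicit formula and equals the lifespan for the linear Airy equation. As a consequence, KdV is globally well posed for bounded data with any positive Hölder regularity, and this is sharp. The datum $\cos((1+x^2)^{3/4})$ has lifespan $4/27$, and a generic continuous quasi-periodic datum has lifespan zero. We also prove unconditional uniqueness in $L^\infty_tL^2_{\rm ul}$. The main tool is a mean-square form of Atkinson's formula for the Weyl function.

## 1. Introduction

Write $z=-\lambda^2/4$ with $\operatorname{Re}\lambda>0$, and let
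$$R_\lambda=(\lambda-\partial_x)^{-1},\qquad R_\lambda f(x)=\int_0^\infty e^{-\lambda a}f(x+a)\,da .$$
Atkinson's formula [1] says that the Weyl function of $-\partial_x^2+q$ on $(x,\infty)$ is $-\lambda/2-R_\lambda q(x)$, up to a small error at high energy. Luger, Teschl and Wöhrer [18] extended it to measures, and showed that the resulting expansion holds in the sense of distributions in $x$. A principal application of such asymptotics is the Cauchy problem
$$q_t=-q'''+3(q^2)',\qquad q(0)=q_0, \tag{KdV}$$
for real data that are neither decaying nor periodic. Zakharov asked what happens when $q_0$ is just a bounded function (see [21]). Deift [8] posed the problem for almost periodic $q_0$.

### Previous results

* KdV is globally well posed in $H^{-1}(\mathbb T)$ (Kappeler–Topalov [10]) and in $H^{-1}(\mathbb R)$ (Killip–Vişan [12]). Global solutions also exist for white noise [11] and for data decaying at $+\infty$ [21].
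* For quasi-periodic data there is a local theory [22, 25]. There is also a global theory for small analytic Diophantine data [4].
* Kotani [17] constructed global solutions for smooth ergodic data. For general bounded data, the best result I know is due to Zhang [23]: every $q_0\in W^{5,\infty}$ has a global classical solution. Certain smooth unbounded data are treated in [16].
* Chapouto, Killip and Vişan [7] proved that bounded solutions are unique and can lose Bohr almost periodicity. They left open whether the solution with datum $\operatorname{sgn}\sin x+\operatorname{sgn}\sin\alpha x$ is global. Uniqueness is also known in $C_tL^2$ on the line [24] and on the circle [2], and for Green solutions in $C_tH^{-1}(\mathbb R)$ [19].

### Definitions

For $\ell\ge1$ and functions on $\mathbb R$, respectively on $[0,T]\times\mathbb R$, put
$$\|f\|_\ell^2=\sup_y\int_y^{y+\ell}|f|^2dx,\qquad [f]_\ell^2=\sup_y\frac1\ell\int_0^T\!\!\int_y^{y+\ell}|f|^2\,dx\,dt .$$
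Let $L^2_{\rm ul}=\{f:\|f\|_1<\infty\}$. Let $H^{-1}_{\rm ul}$ be the space of real tempered distributions with $\|R_1q\|_1<\infty$. It contains all uniformly locally finite real measures. We write $\Delta_hf=f(\cdot+h)-f$. For a symbol $b(\eta)$, $b_N$ denotes the Fourier multiplier $b(\xi/N)$.

A **weak solution** on $[0,T]$ is a bounded map $q:[0,T]\to H^{-1}_{\rm ul}$ such that $R_1q\in C([0,T];L^2_{\rm loc})$, $[q]_1<\infty$, and the equation holds in distributions.

Let $\psi_\pm$ be the solutions of $-\psi''+q\psi=z\psi$ that decay at $\pm\infty$, and let $m_\pm=\psi_\pm'/\psi_\pm$ be the Weyl functions. A **Lax solution** is a weak solution such that, for all sufficiently negative $z$,
$$\partial_tm_\pm=\big((2q+4z)m_\pm-q'\big)' \tag{1.1}$$
in distributions. This is the evolution dictated by the Lax pair (cf. [20]). Related notions of solution appear in [11, 14]. By Theorem 2, the condition is automatic under mild regularity.

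Let $\mathcal B$ be the set of real even $\beta\in C_c^\infty(\{|\eta|>1\})$. Define
$$A(q_0)=\sup_{N\ge1}\|R_Nq_0\|_{N^2}^2,\qquad E_{\beta,T}(q_0;y,M)=\int_M^\infty\!\!\int_y^{y+3TN^2}|\beta_Nq_0|^2\,dx\,\frac{dN}{N^3}.$$
Note that $A(q_0)\le2\|q_0\|_1^2$ for $q_0\in L^2_{\rm ul}$. If $A(q_0)=\infty$, put $T_*(q_0)=0$. Otherwise put
$$T_*(q_0)=\sup\Big\{T\ge0:\ \sup_yE_{\beta,T}(q_0;y,1)<\infty\ \text{ for all }\beta\in\mathcal B\Big\}.$$
Linear waves of frequency $N$ move left with speed $3N^2$. So $E_{\beta,T}$ measures the $H^{-1}$ mass that can reach the point $y$ by time $T$.

### New results

**Theorem 1 (exact lifespan).** *Let $q_0\in H^{-1}_{\rm ul}$. If $0<T<T_*(q_0)$, then (KdV) has exactly one Lax solution on $[0,T]$. If $T>T_*(q_0)$, it has none.*

*Likewise, the Airy equation $q_t=-q'''$ with datum $q_0$ has a weak solution on $[0,T]$ if $T<T_*(q_0)$, and none if $T>T_*(q_0)$.*

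**Theorem 2 (uniqueness).**

*(a) Two Lax solutions with the same initial value coincide.*

*(b) A weak solution is a Lax solution if $R_1q$ is bounded, or if for some $s>1/6$*
$$\sup_t\|R_1\Delta_hq(t)\|_1+[\Delta_hq]_1\le C|h|^s\qquad(h\in\mathbb R). \tag{1.2}$$
*In particular, distributional solutions in $L^\infty([0,T];L^2_{\rm ul})$ that are continuous in time as distributions are determined by their initial values.*

For $0<s<1$, let $B^s$ be the space of real functions with $\|f\|_1+\sup_{h\neq0}|h|^{-s}\|\Delta_hf\|_1<\infty$. It contains $H^s_{\rm ul}$ and the bounded $s$-Hölder functions.

**Theorem 3 (global well-posedness).**

*(a) The data with $T_*=\infty$ form a vector space. It contains $B^s$ for every $0<s<1$, $H^{-1}(\mathbb R)$, $L^p(\mathbb R)$ for $1\le p<\infty$, and all periodic $L^2_{\rm loc}$ functions of all periods.*

*(b) For $q_0\in B^s$, the solution satisfies (1.2) on each $[0,T]$ with exponent $\min(s,1/4)$. On bounded subsets of $B^s$, the solution map is uniformly continuous from the norm $\|R_1q_0\|_1$ to the norm $\sup_t\|R_1q\|_1+[q]_1$.*

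Applying (b) to translates of $q_0$ shows that almost periodic data in $B^s$ remain almost periodic in $H^{-1}_{\rm ul}$ for all time. The square-wave datum of [7] lies in $B^{1/2}$, so it has a global Lax solution for every $\alpha$.

**Theorem 4 (sharpness).**

*(a) For $a>0$, the datum $\cos\big(a(1+x^2)^{3/4}\big)$ has $T_*=4/(27a^2)$.*

*(b) Let $\alpha$ be irrational. For $F$ in a dense $G_\delta$ subset of $C(\mathbb T^2;\mathbb R)$, the datum $F(x,\alpha x)$ has $T_*=0$. In particular, it has no bounded solution, and none in $L^\infty_tL^2_{\rm ul}$, on any interval $[0,T]$.*

So every Hölder continuous $F$ gives a global solution, while for generic continuous $F$ Deift's problem fails already at the level of existence.

The non-existence statements concern the classes defined above. They do not exclude evolutions with $[q]_1=\infty$, such as the rough periodic ones of [10]. We do not treat the endpoint $T=T_*$, or regularity beyond (1.2).

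**Origin of the methods.** The use of the Miura–Gardner transform together with local smoothing at $H^{-1}$ regularity comes from [6, 12, 14]. Superposing conserved quantities over the spectral parameter comes from [13, 15]. Here we superpose local conservation laws by the Helffer–Sjöstrand formula [9], and find that each frequency is transported at its linear group velocity up to a summable error. The uniqueness proof adapts Bennewitz's proof [3] of the local Borg–Marchenko theorem to the time variable.

## 2. Atkinson's formula in mean square

Convolution in $x$ with a finite measure is bounded in $\|\cdot\|_\ell$ and in $[\cdot]_\ell$, with norm at most the total variation. Also $[f]_{\ell'}^2\le2[f]_\ell^2$ for $\ell'\ge\ell$. The identity $R_\lambda=(1+(\lambda'-\lambda)R_\lambda)R_{\lambda'}$ gives
$$\|R_\lambda q\|_\ell\le\Big(1+\frac{|\lambda-\lambda'|}{\operatorname{Re}\lambda}\Big)\|R_{\lambda'}q\|_\ell . \tag{2.1}$$

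In this section $q$ has the bounds and continuity required of a weak solution. Put
$$\mu=\operatorname{Re}\lambda,\qquad v=R_\lambda q,\qquad\delta=\delta(\lambda)=\mu^{-1/2}\sup_t\|v(t)\|_1 .$$

**Lemma 2.1.** *Suppose $\mu\ge1$ and $\delta\le1/100$. Then for each $t$ the equation*
$$\lambda w-w'+w^2=q$$
*has a unique solution with $\|w\|_1\le\mu^{1/2}/50$. It is analytic in $\lambda$. With an absolute constant $C$,*
$$\|w-v\|_\ell\le4\delta\|v\|_\ell,\qquad\mu[w]_\ell\le2[q]_\ell,\qquad[w^2]_\ell+\frac{\mu}{|\lambda|}[(w-v)']_\ell\le C\delta[q]_\ell . \tag{2.2}$$
*For two such potentials,*
$$\int e^{-|x|/2}|w_1-w_2|^2dx\le4\int e^{-|x|/2}|v_1-v_2|^2dx. \tag{2.3}$$

*Proof.* The equation is equivalent to $w=v-R_\lambda(w^2)$. Since $\mu\ge1$, Cauchy–Schwarz gives
$$|R_\lambda(fg)|^2\le2\|f\|_1^2\,R_\mu(|g|^2). \tag{2.4}$$
Hence $\|R_\lambda(fg)\|_\ell\le(2/\mu)^{1/2}\|f\|_1\|g\|_\ell$, and the map $w\mapsto v-R_\lambda(w^2)$ is a contraction of the stated ball. Its fixed point satisfies $\|w\|_1\le2\|v\|_1$. It is analytic in $\lambda$, being a locally uniform limit of Picard iterates. Integrating (2.4) against $e^{-|x|/2}$, with $f=w_1+w_2$ and $g=w_1-w_2$, gives (2.3).

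With $f=g=w$, (2.4) gives $\|w-v\|_\ell\le3\delta\|w\|_\ell$ and $[w-v]_\ell\le3\delta[w]_\ell$. Since $\mu[v]_\ell\le[q]_\ell$, the first two bounds in (2.2) follow. So does $\mu[w-v]_\ell\le6\delta[q]_\ell$.

Next, $|v|^2\le\mu^{-1}R_\mu|q|^2$ and $|w-v|^2\le\mu R_\mu|w|^2$. Thus $|w|^2\le2R_1g$, where $g=\mu^{-1}|q|^2+\mu|w|^2$. For $x'\le x\le x'+1$ we have $R_1g(x)\le eR_1g(x')$. Therefore
$$\int_{x'}^{x'+1}|w|^4dx\le2e\|w\|_1^2R_1g(x')\le C\delta^2\mu R_1g(x').$$
Integrating in $t$ and in $x'\in[y-1,y+\ell]$ gives $[w^2]_\ell\le C\delta[q]_\ell$. Finally, $(w-v)'=\lambda(w-v)+w^2$. ∎

Write $w_+=w$. By reflection we obtain a solution $w_-$ of $\lambda w_-+w_-'+w_-^2=q$. It obeys the same estimates, with $(\lambda+\partial_x)^{-1}$ in place of $R_\lambda$. The norms $\|(1\pm\partial_x)^{-1}q\|_1$ are equivalent.

The functions $\exp\big(\mp(\lambda x/2+\int_0^xw_\pm)\big)$ solve $-\psi''+q\psi=z\psi$. They decay exponentially at $\pm\infty$ and grow at $\mp\infty$. Hence
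$$m_\pm=\mp(\lambda/2+w_\pm),$$
and (2.2) is a mean-square version of Atkinson's formula. Substituting $q=m'+m^2+z$ gives
$$(2q+4z)m_\pm-q'=\mp\big(-\tfrac12\lambda^3-w_\pm''+3\lambda w_\pm^2+2w_\pm^3\big). \tag{2.5}$$
So (1.1) says that $w_\pm$ solve the Gardner equation
$$w_t=-w'''+(3\lambda w^2+2w^3)'. \tag{2.6}$$

Call $\lambda$ **good** if $\mu\ge2$ and $\delta(\lambda)\le1/300$, and similarly for $w_-$. By (2.1), all large $\lambda$ in a sector $|\arg\lambda|\le\pi/2-\varepsilon$ are good.

**Lemma 2.2.** *Let $q$ be a Lax solution and let $\lambda$ be good. Then (2.6) holds. For $\Phi\in C_c^\infty([0,T]\times\mathbb R)$ and $\tau\le T$,*
$$\int\Phi w^2dx\,\Big|_0^\tau=\int_0^\tau\!\!\int(\Phi_t+\Phi''')w^2-\Phi'\big(3w'^2+4\lambda w^3+3w^4\big)\,dx\,dt. \tag{2.7}$$
*If $N$ is real and good and $\ell\le N^2$, then with an absolute constant $C$,*
$$\sup_t\|R_Nq\|_{N^2}^2\le C[q]_\ell^2+C\min\big\{\|R_Nq(0)\|_{N^2}^2,\ T^{-1}[q]_\ell^2\big\}. \tag{2.8}$$

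*Proof.* On the open set $\{\mu>1,\ \delta<1/100\}$, the map $\lambda\mapsto w$ is analytic into $L^2_{\rm loc}([0,T]\times\mathbb R)$ and locally bounded in $L^4_{\rm loc}$. Hence it is analytic into $L^4_{\rm loc}$. By (2.1), this set contains the half-line $\lambda+[0,\infty)$ for each good $\lambda$. It also contains all large $\lambda$ with $|\arg\lambda|\le\pi/4$. So (2.6) extends from large real $\lambda$ to all good $\lambda$.

By Lemma 2.1, $w\in C_tL^2_{\rm loc}\cap L^2_tH^1_{\rm loc}\subset L^6_{\rm loc}$. The nonlinear term $6(\lambda w+w^2)w'$ is therefore in $L^{6/5}_{\rm loc}$. Mollify (2.6) in $x$, multiply by $2\Phi$ times the mollified $w$, and pass to the limit. This gives (2.7).

Now take $\Phi=\varphi((x-y)/N^2)$, with $0\le\varphi\in C_c^\infty$ equal to $1$ on $[0,1]$, and put $I(t)=\int\Phi w^2dx$. By (2.7) and (2.2), $|I(t)-I(t')|\le C[q]_\ell^2$ and $\int_0^TI\,dt\le C[q]_\ell^2$. Since $\|w\|_{N^2}$ and $\|v\|_{N^2}$ are comparable, (2.8) follows. ∎

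The real $N\ge1$ that are not good form a bounded set, on which we can use (2.1). Thus every Lax solution satisfies
$$\sup_{N\ge1}\sup_t\|R_Nq(t)\|_{N^2}\le C\big(T,\ \sup\nolimits_t\|R_1q\|_1,\ [q]_1\big). \tag{2.9}$$

## 3. Proof of Theorem 2

### Part (a)

**Step 1: time-dependent Weyl solutions.** Let $q$ be a Lax solution, and let $\lambda$ be good for both signs. Fix $\phi\in C_c^\infty$ with $\int\phi=1$. Define $W_\pm$ by $W_\pm'=w_\pm$ and
$$\int\phi W_\pm(t)\,dx=\int_0^t\!\!\int-\phi''w_\pm+\phi\,(3\lambda w_\pm^2+2w_\pm^3)\,dx\,dt'.$$
By (2.6), $\partial_tW_\pm=-w_\pm''+3\lambda w_\pm^2+2w_\pm^3$. Normalize the Weyl solutions by
$$\psi_\pm=\exp\big(\mp(\tfrac12\lambda x-\tfrac12\lambda^3t+W_\pm)\big).$$
We have $W_\pm\in C_tH^1_{\rm loc}$ and $\partial_tW_\pm\in L^2_tH^{-1}_{\rm loc}$, so the chain rule applies. By (2.5), both $\psi_\pm$ solve
$$-\psi''+q\psi=z\psi,\qquad\psi_t=(3q+4z)\psi'-(q\psi)'. \tag{3.1}$$
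Let $\lambda\to\infty$ with $|\arg\lambda|\le3\pi/8$. Then $\|w_\pm\|_1+|\lambda|[w_\pm]_1+[w_\pm^2]_1=O(1)$ by (2.1) and (2.2). Hence
$$W_\pm(t,x)=O(1),\quad\text{locally uniformly in }x. \tag{3.2}$$

**Step 2: an entire fundamental system.** Let $u=R_1q$, so that $q=u-u'$. Fix a large $r$, let $|z|<r$, and put $h=\varepsilon r^{-1/2}$ with a small constant $\varepsilon$. In terms of $Y=(\psi,\,h(\psi'+u\psi))$, the first equation in (3.1) reads
$$Y'=\frac1h\begin{pmatrix}0&1\\0&0\end{pmatrix}Y+\begin{pmatrix}-u&0\\h(u-u^2-z)&u\end{pmatrix}Y .$$
The second matrix has norm $O(\varepsilon^{1/2})$ in $L^1(0,h)$. So on $[0,h]$,
$$\psi(x)=Y_1(0)+Y_2(0)\,x/h+O(\varepsilon^{1/2}|Y(0)|).$$

Choose $\phi_1,\phi_2\in C_c^\infty(0,1)$ with $\int\phi_ix^{j-1}dx=\delta_{ij}$, and put $\Lambda_i\psi=h^{-1}\int\phi_i(x/h)\psi\,dx$. For small $\varepsilon$, independent of $r$, there are unique solutions $e_1,e_2$ of $-e''+q(t)e=ze$ with $\Lambda_ie_j=\delta_{ij}$. They are continuous in $t$ and analytic in $|z|<r$. They satisfy
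$$\|e_j\|_{L^\infty(0,h)}+h^{1/2}\|e_j'\|_{L^2(0,h)}\le C,\qquad|e_j(t,x)|\le Ce^{C(1+|x|)r^{1/2}},$$
the last bound by Gronwall's inequality.

If $\psi$ is a linear combination of $\psi_\pm$, then $\psi=\sum a_j(t)e_j$ with $a_j=\Lambda_j\psi$. By (3.1),
$$\dot a=G(t,z)a,\qquad G_{ij}=\Lambda_i\big((3q+4z)e_j'-(qe_j)'\big). \tag{3.3}$$
The matrix $G$ is defined and analytic in the whole disc $|z|<r$, and
$$|G|\le Cr^{3/2}\big(1+\|q(t)\|_{L^2(0,1)}\big).$$

For all $|z|<r$ we now define two functions $\mathsf c,\mathsf s$ of the form $\sum a_je_j$ by solving (3.3). The initial conditions are that $(\psi,\psi'+u\psi)$ equals $(1,0)$, respectively $(0,1)$, at $t=x=0$. For fixed $(t,x)$, these functions are analytic in $z$ and bounded by $\exp(Cr^{3/2})$.

For good $\lambda$, they are the constant linear combinations of $\psi_\pm$ with these initial conditions. By the identity theorem they do not depend on $r$. So $\mathsf c(t,x;z)$ and $\mathsf s(t,x;z)$ are entire functions of order at most $3/2$.

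**Step 3: comparison.** Let $q_1,q_2$ be Lax solutions with the same initial value. Fix $(t,x)$ and put $F(z)=\mathsf c_1\mathsf s_2-\mathsf s_1\mathsf c_2$. At time $0$ we have $\psi_{1,\pm}=\psi_{2,\pm}$. Hence $\psi_{j,\pm}$ is a combination of $\mathsf c_j,\mathsf s_j$ with coefficients independent of $j$, and
$$\mathcal W\,F(z)=\psi_{1,+}\psi_{2,-}-\psi_{1,-}\psi_{2,+}=e^{W_{2,-}-W_{1,+}}-e^{W_{1,-}-W_{2,+}}. \tag{3.4}$$
Here $\mathcal W$ is the Wronskian of $\psi_\pm$ at time $0$. It satisfies $\mathcal We^{W_+-W_-}=\lambda+w_++w_-$. Integrating this over $[0,1]$ and using (3.2) gives $|\mathcal W|\ge c|\lambda|$ for large $\lambda$ in the sector.

By (3.2) and (3.4), $F(z)\to0$ along the four rays $\arg z=\pm\pi/4,\pm3\pi/4$. Since $F$ has order less than $2$, the Phragmén–Lindelöf and Liouville theorems give $F\equiv0$.

For large real $\lambda$, (3.4) now gives $W_{1,+}+W_{1,-}=W_{2,+}+W_{2,-}$. Hence $w_{1,+}+w_{1,-}=w_{2,+}+w_{2,-}$. By (2.2), $\lambda w_\pm=q\pm w_\pm'-w_\pm^2\to q$ in distributions as $\lambda\to\infty$. Therefore $q_1=q_2$. ∎

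### Part (b)

We treat $w_+$; the case of $w_-$ is symmetric. Fix a good real $\lambda\ge4$. Let $q_\varepsilon$ be the mollification of $q$ in $x$ by a nonnegative kernel supported in $[-\varepsilon,\varepsilon]$. Let $J$ denote this mollification followed by one in $t$ at scale $\varepsilon'$. We work on a compact subinterval of $(0,T)$.

The function $\tilde q=Jq$ has bounded derivatives of all orders, and
$$\tilde q_t+\tilde q'''-6\tilde q\tilde q'=3\Sigma',\qquad\Sigma=J(q^2)-(Jq)^2\ge0 .$$
Let $\tilde w$ correspond to $\tilde q$. The map $v\mapsto w$ is smooth on a ball of $L^2_{\rm ul}$ and commutes with translations. Hence $\tilde w$ is smooth, with all derivatives bounded in $x$.

Put $\Gamma=\tilde w_t+\tilde w'''-6(\lambda\tilde w+\tilde w^2)\tilde w'$. Miura's identity gives $(\lambda+2\tilde w-\partial_x)\Gamma=3\Sigma'$. The only bounded solution of this equation is
$$\Gamma(x)=-3\Sigma(x)+3\int_0^\infty e^{-\lambda a-2\int_x^{x+a}\tilde w}\,\big((\lambda+2\tilde w)\Sigma\big)(x+a)\,da .$$
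The exponential is at most $C_\lambda e^{-\lambda a/2}$. By (2.4), $\|\tilde w\|_{L^\infty}\le C_\lambda(1+\|R_1q_\varepsilon\|_{L^\infty})$. Moreover, the variance $(q^2)_\varepsilon-q_\varepsilon^2$ is at most the average of $|\Delta_hq|^2$ against the mollifier. Thus
$$\limsup_{\varepsilon'\to0}\iint e^{-|x|}|\Gamma|\le C_\lambda\big(1+\|R_1q_\varepsilon\|_{L^\infty}\big)\sup_{|h|\le\varepsilon}\iint e^{-|x|}|\Delta_hq|^2. \tag{3.5}$$

If $R_1q$ is bounded, the right side tends to $0$ with $\varepsilon$. Suppose instead that (1.2) holds, where we may assume $s<1/2$. Cauchy–Schwarz gives $\|R_1q_\varepsilon-R_1q_{2\varepsilon}\|_{L^\infty}\le C\varepsilon^{s-1/2}$. Summing dyadically gives $\|R_1q_\varepsilon\|_{L^\infty}\le C\varepsilon^{s-1/2}$. The right side of (3.5) is then $O(\varepsilon^{3s-1/2})$, which again tends to $0$.

So $\Gamma\to0$ in $L^1_{\rm loc}$ along a suitable sequence $\varepsilon,\varepsilon'\to0$. By (2.3) and the $L^4$ bound in (2.2), $\tilde w\to w$ in $L^3_{\rm loc}$. This proves (2.6).

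Finally, if $q$ is bounded in $L^2_{\rm ul}$, then $R_1q$ is bounded in $L^\infty$ and in $H^1_{\rm loc}$. Continuity in distributions then implies $R_1q\in C_tL^2_{\rm loc}$. This gives the last assertion of the theorem. ∎

## 4. Each frequency travels at its group velocity

We use the following observation repeatedly. Let $B$ be a bilinear integral form that is bounded for a translation invariant norm $\mathcal N$. Suppose that
$$|B(g(\cdot+a),h(\cdot+a))-B(g,h)|\le C|a|\,\mathcal N(g)\mathcal N(h).$$
Let $k$ be a finite measure and $\check k$ its reflection. Moving the convolution from the first argument to the second gives
$$|B(k*g,k*g)-B(g,\check k*k*g)|\le C\,\mathcal N(g)^2\int d|k|\int|a|\,d|k|(a). \tag{4.1}$$
If $k$ has symbol $m(\xi)$, then $\check k*k$ has symbol $m(\xi)m(-\xi)$. For a multiplier $m_N$ with $m\in C_c^\infty$, the right side of (4.1) is $O(N^{-1}\mathcal N(g)^2)$.

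Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,-1]$, $\chi'>0$ on $(-1,2)$, and $\chi=1$ on $[2,\infty)$. Let $\theta\ge1$ and $0<a_1<a_2$. Let $\Theta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,a_1]$ and to $0$ on $[a_2,\infty)$. For $y\in\mathbb R$ and $1\le\ell\le N^2$ put
$$\Phi=\chi\Big(\frac{x-y}{\ell}\Big)\Theta\Big(\frac{x-y}{N^2}+3\theta^2t\Big),\qquad\Psi_1=\ell^{-1}\chi'\,\Theta,\qquad\Psi_2=-N^{-2}\chi\,\Theta',$$
with the same arguments in all three. Then $\Psi_j\ge0$, $\Phi'=\Psi_1-\Psi_2$, and $\Phi_t=-3\theta^2N^2\Psi_2$.

**Proposition 4.1.** *Let $q$ be a Lax solution on $[0,\tau]$, where $\tau\le T$. Let $K\ge1$ satisfy*
$$\sup_t\|R_Nq\|_{N^2}^2+[q]_\ell^2\le K. \tag{4.2}$$
*Let $b\in C_c^\infty$ be real, even, and constant near $0$. Put $f=b_Nq$ and*
$$Q=N^{-2}\int\Phi f^2dx\,\Big|_0^\tau+3N^{-2}\int_0^\tau\!\!\int\Psi_1f'^2\,dx\,dt .$$

*(i) If $\operatorname{supp}b\subset\{|\eta|<\theta\}$, then $Q\le CK^{3/2}N^{-1/2}$.*

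*(ii) If $\operatorname{supp}b\subset\{|\eta|>\theta\}$, then $Q\ge-CK^{3/2}N^{-1/2}$.*

*The constant depends only on $T,\theta,\chi,\Theta$ and $b$.*

*Proof.* Put $\varepsilon=(K/N)^{1/2}$, and note that $\varepsilon\ge1/N$. Define
$$D(g,h)=\int\Phi gh\,dx\,\Big|_0^\tau-\int_0^\tau\!\!\int\big(\Phi_tgh-3\Phi'g'h'\big)\,dx\,dt,\qquad\mathcal N(g)=\sup_t\|g\|_{N^2}+[g']_\ell .$$
The functions $\Phi,\Phi_t,\Phi',\Phi_t'$ are bounded and supported in an interval $I_2$ of length $CN^2$. With $I_1=[y-\ell,y+2\ell]$,
$$|\Phi'|+|\Phi''|+|\Phi'''|+|\Psi_j|+|\Psi_j'|\le C\big(\ell^{-1}\mathbf 1_{I_1}+N^{-2}\mathbf 1_{I_2}\big). \tag{4.3}$$
So $|D(g,h)|\le C\mathcal N(g)\mathcal N(h)$, and the same bound holds with $\Phi'$ in place of $\Phi$. Hence (4.1) applies to $D$.

Put $u=R_Nq$. Since $u'=Nu-q$, we have $\mathcal N(u)^2\le CK$.

**Step 1: one spectral parameter.** Let $\lambda=N\zeta$, with $\zeta$ in a fixed bounded set and $\sigma=\operatorname{Re}\zeta>0$. Then $v=R_\lambda q=k*u$, where $k$ is the kernel of $1+(N-\lambda)R_\lambda$. It satisfies
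$$\int d|k|\le C\sigma^{-1},\qquad\int|a|\,d|k|\le C\sigma^{-2}N^{-1}.$$
Thus $\mathcal N(v)\le C\sigma^{-1}K^{1/2}$ and $\delta(\lambda)\le C\sigma^{-3/2}\varepsilon$. We claim that
$$|D(v,v)|\le C\sigma^{-4}\varepsilon K. \tag{4.4}$$

If $\lambda$ is not good, then $N\sigma<2$ or $\delta>1/300$. In either case $1\le C\sigma^{-2}\varepsilon$, and (4.4) follows from the trivial bound $|D(v,v)|\le C\sigma^{-2}K$.

If $\lambda$ is good, then (2.7), (4.3) and (2.2) give
$$|D(w,w)|\le C\big([w]_\ell^2+N[w]_\ell[w^2]_\ell+[w^2]_\ell^2\big)\le C\big(\sigma^{-2}N^{-2}+\sigma^{-1}\delta\big)K .$$
By (2.2) we also have $\mathcal N(w-v)\le C\sigma^{-1}\delta K^{1/2}$. Hence $|D(v,v)-D(w,w)|\le C\sigma^{-2}\delta K$, and (4.4) follows.

In the variable $\eta=\xi/N$, the symbol of $\check k*k$ is $(1+\eta^2)/(\zeta^2+\eta^2)$. By (4.1) and (4.4),
$$\Big|D\Big(u,\Big(\frac{1+\eta^2}{\zeta^2+\eta^2}\Big)_{\!N}u\Big)\Big|\le C\sigma^{-4}\varepsilon K. \tag{4.5}$$

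**Step 2: superposition.** Write $b(\eta)^2=F(\eta^2)$, with $F\in C_c^\infty(\mathbb R)$ constant near $0$. Let $\rho\in C_c^\infty$ equal $1$ near $0$, and put
$$\tilde F(x_1+ix_2)=\rho(x_2)\sum_{j=0}^4F^{(j)}(x_1)\frac{(ix_2)^j}{j!}.$$
Then $\bar\partial\tilde F$ has compact support and is $O(|x_2|^4)$. The Cauchy–Pompeiu formula gives
$$F(\eta^2)=\frac1\pi\int_{\mathbb C}\frac{\bar\partial\tilde F(\omega)}{\eta^2-\omega}\,d^2\omega .$$
Substitute $\omega=-\zeta^2$ with $\operatorname{Re}\zeta>0$. Since $|\operatorname{Im}\omega|\le C\sigma$ on the support, we obtain a boundedly supported complex measure $\nu$ with
$$b(\eta)^2=\int\frac{d\nu(\zeta)}{\zeta^2+\eta^2},\qquad\int\sigma^{-4}\,d|\nu|<\infty .$$
Integrating (4.5) against $\nu$ gives $|D(u,((1+\eta^2)b^2)_Nu)|\le C\varepsilon K$.

Now $N^{-1}f=((1-i\eta)b)_Nu$. Another application of (4.1) gives $N^{-2}|D(f,f)|\le C\varepsilon K$. Written out, this is
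$$\Big|Q+3\iint\Psi_2\big(\theta^2f^2-N^{-2}f'^2\big)\Big|\le C\varepsilon K. \tag{4.6}$$

**Step 3: the sign.** By (4.3), estimate (4.1) also applies to the forms $\iint\Psi_jgh$, with the norm $[\cdot]_\ell$. Suppose that $\pm(\kappa^2-\eta^2)>0$ on $\operatorname{supp}b$, for some $\kappa$ and one choice of sign. Then $d=b\,|\kappa^2-\eta^2|^{1/2}$ is real, even and smooth. Applying (4.1) to the symbols $b$, $i\eta b$ and $d$ gives
$$\pm\iint\Psi_j\big(\kappa^2f^2-N^{-2}f'^2\big)=\iint\Psi_j(d_Nq)^2+O(K/N)\ge-CK/N. \tag{4.7}$$
Taking $j=2$ and $\kappa=\theta$, and inserting this in (4.6), proves (i) and (ii). ∎

## 5. Proof of Theorem 1

We need a commutator bound. Let $\varphi=\varphi_0((x-y)/\ell)$ with a fixed $\varphi_0\in C_c^\infty$, and let $m$ range over a bounded subset of $C_c^\infty$. Then
$$\|(\varphi m_N-m_N\varphi)g\|_{L^2}\le\frac CN\|g\|_\ell,\qquad\ell^{-1/2}\|(\varphi m_N-m_N\varphi)g\|_{L^2_{t,x}}\le\frac CN[g]_\ell. \tag{5.1}$$
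Indeed, $\Delta_a\varphi$ is $O(|a|)$ and is supported in two intervals of length $C\ell$, while the kernel of $m_N$ has first absolute moment $O(1/N)$.

### 5.1 Necessity

Let $q$ be a Lax solution on $[0,T]$. We show that $T_*(q_0)\ge T$. By (2.9), $A(q_0)<\infty$, and (4.2) holds with $\ell=1$ and a single $K$ for all $N\geq1$.

Let $T_1<T$ and $\beta\in\mathcal B$. Apply Proposition 4.1(ii) with $b=\beta$, $\theta=\ell=1$, $\tau=T$ and $3T_1<a_1<a_2<3T$. For large $N$ we have $\Phi(T,\cdot)=0$, and $\Phi(0,\cdot)=1$ on $[y+2,\,y+2+3T_1N^2]$. Hence, with $m=i\eta\beta$,
$$N^{-2}\int_{y+2}^{y+2+3T_1N^2}|\beta_Nq_0|^2dx\le C\int_0^T\!\!\int_{y-1}^{y+2}|m_Nq|^2\,dx\,dt+CN^{-1/2}.$$
After enlarging $C$, this holds for all $N\ge1$ and all $y$.

Take a cutoff $\varphi$ equal to $1$ on $[y-1,y+2]$. By (5.1), the double integral is at most $2\|m_N(\varphi q)\|^2_{L^2_{t,x}}+CN^{-2}$. Now integrate against $dN/N$ and use Plancherel's theorem. This gives $\sup_yE_{\beta,T_1}(q_0;y,1)<\infty$, as required.

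### 5.2 A high-frequency estimate

Fix $T<T'$. Choose $\theta>1$ and $0<\gamma\le1$ with $\theta^2T+\gamma\le T'$. Choose $\beta\in\mathcal B$ supported in $1<|\eta|<\theta$, with $\int_0^\infty\beta(a)^2da/a=1$. Put $p(\eta)=\int_{|\eta|}^\infty\beta(a)^2da/a$. Then $p\in C_c^\infty(-\theta,\theta)$ equals $1$ near $0$, and
$$1-p_M=\int_M^\infty\beta_N^2\,\frac{dN}N .$$
Abbreviate $E=E_{\beta,T'}$. Constants may now depend on these choices.

**Lemma 5.1.** *Let $q$ be a Lax solution on $[0,\tau]$, where $\tau\le T$. Let $1\le N_0\le M$ and $1\le\ell\le\gamma M^2$. Suppose (4.2) holds for all $N\ge M$. Then for every $y$,*
$$\sup_t\int_y^{y+\ell}|(1-p_M)R_{N_0}q|^2dx+\frac1\ell\int_0^\tau\!\!\int_y^{y+\ell}|(1-p_M)q|^2dx\,dt\le C\sum_{j=0}^2E(q(0);y-j\ell,M)+\frac{CK^{3/2}}{M^{1/2}}. \tag{5.2}$$
*Moreover,*
$$M^{-2}\sup_t\|p_Mq\|_\ell^2\le CA(q(0))+CK^{3/2}M^{-1/2}. \tag{5.3}$$

*Proof.* Take $a_1=3\theta^2T+\gamma$ and $a_2=a_1+\gamma$, and let $N\ge M$. Then $\Phi\ge c$ and $\Psi_1\ge c/\ell$ on $[0,T]\times[y,y+\ell]$. Also $\Phi(0,\cdot)$ is supported in $[y-\ell,\,y-\ell+3T'N^2]$.

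Apply Proposition 4.1(i) on each interval $[0,t]\subset[0,\tau]$. For $f=\beta_Nq$ and for $f=p_Nq$ we get
$$\frac1{N^2}\sup_t\int_y^{y+\ell}f^2+\frac1\ell\int_0^\tau\!\!\int_y^{y+\ell}f^2\le\frac C{N^2}\int_{y-\ell}^{y-\ell+3T'N^2}f(0)^2+\frac{CK^{3/2}}{N^{1/2}}, \tag{5.4}$$
where the second term on the left is omitted when $f=p_Nq$. For $f=\beta_Nq$, that term comes from (4.7) with $j=\kappa=1$.

Since $M^{-1}p_Mq=((1-i\eta)p)_MR_Mq$, the case $f=p_Mq$ gives (5.3).

For (5.2), write
$$(1-p_M)R_{N_0}q=\int_M^\infty m^{(N)}_N\big(N^{-1}\beta_Nq\big)\frac{dN}N,\qquad m^{(N)}(\eta)=\frac{\beta(\eta)}{N_0/N-i\eta}.$$
The symbols $m^{(N)}$ are bounded in $C_c^\infty$, and $|m^{(N)}|\le|\beta|$. By Plancherel and Cauchy–Schwarz, any family $g_N\in L^2$ satisfies
$$\Big\|\int m_N^{(N)}g_N\frac{dN}N\Big\|_{L^2}^2\le\int\|g_N\|_{L^2}^2\frac{dN}N .$$
Take a cutoff $0\le\varphi\le1$ equal to $1$ on $[y,y+\ell]$ and supported in $[y-\ell,y+2\ell]$. Commute it past $m_N^{(N)}$, using (5.1) and $\|N^{-1}\beta_Nq\|_\ell\le CK^{1/2}$. This gives
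$$\|\varphi(1-p_M)R_{N_0}q\|_{L^2}^2\le2\int_M^\infty N^{-2}\|\varphi\beta_Nq\|_{L^2}^2\frac{dN}N+CKM^{-2}.$$
Now apply (5.4) on three consecutive intervals of length $\ell$. This bounds the first term in (5.2). The second is bounded in the same way in $L^2_{t,x}$, starting from $(1-p_M)q=\int_M^\infty\beta_N(\beta_Nq)\,dN/N$. ∎

### 5.3 The a priori bound

Real data in $C_c^\infty$ have global solutions in $C_tH^k$ for every $k$ (Bona–Smith [5]). These are Lax solutions by Theorem 2(b).

**Lemma 5.2.** *Let $q$ be such a solution, and suppose $H\ge1+A(q(0))+\sup_yE(q(0);y,1)$. Then on $[0,T]$,*
$$\sup_t\|R_1q\|_1+[q]_1\le C(H). \tag{5.5}$$

*Proof.* Let $N_0=C_2H$, with $C_2$ large, and let $\ell=\gamma N_0^2$. Put
$$K(\tau)=H+\sup_{t\le\tau}\|R_{N_0}q(t)\|_\ell^2+[q]_\ell^2,$$
where the last norm is taken over $[0,\tau]$. The function $K$ is continuous, and $K(0)\le2H$.

Suppose $K(\tau)\le10^{-6}N_0$. By (2.1), every real $N\ge N_0$ is then good on $[0,\tau]$. By (2.8), hypothesis (4.2) holds for all $N\ge N_0$ with constant $CK(\tau)$.

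Apply Lemma 5.1 with $M=N_0$. Estimate (5.2) controls the high frequencies. For the low frequencies, use (5.3) together with
$$\sup_t\|p_{N_0}R_{N_0}q\|_\ell^2+[p_{N_0}q]_\ell^2\le(1+T/\gamma)\,N_0^{-2}\sup_t\|p_{N_0}q\|_\ell^2 .$$
We obtain
$$K(\tau)\le C_1H+C_1K(\tau)^{3/2}N_0^{-1/2},$$
with $C_1\ge2$ independent of $N_0$, $\tau$ and $q$.

If $C_2$ is large enough, $K(\tau)\le3C_1H$ therefore implies $K(\tau)\le2C_1H$. By continuity, $K(T)\le2C_1H$. Finally, $\|R_1q\|_1\le N_0\|R_{N_0}q\|_\ell$ and $[q]_1^2\le\ell[q]_\ell^2$. ∎

### 5.4 Compactness

**Lemma 5.3.** *Let $q_n$ be Lax solutions on $[0,T]$ with $\sup_t\|R_1q_n\|_1+[q_n]_1$ bounded. Suppose that for each $y$,*
$$\lim_{M\to\infty}\sup_nE(q_n(0);y,M)=0.$$
*Then there is a Lax solution $q$ such that, along a subsequence, $R_1q_n\to R_1q$ in $C_tL^2_{\rm loc}$ and $q_n\to q$ in $L^2_{\rm loc}([0,T]\times\mathbb R)$.*

*Proof.* By (2.9), Lemma 5.1 applies with $N_0=\ell=1$ and a single $K$. So $(1-p_M)R_1q_n$ and $(1-p_M)q_n$ tend to $0$ in the two stated topologies as $M\to\infty$, uniformly in $n$.

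For fixed $M$, the functions $p_MR_1q_n$ and all their $x$-derivatives are uniformly bounded. Splitting $q_n=p_Mq_n+(1-p_M)q_n$, we see that for each $y$,
$$\sup_n\int_{t_1}^{t_2}\!\!\int_y^{y+1}q_n^2\,dx\,dt\to0\qquad\text{as }t_2-t_1\to0 .$$
By the equation, $\partial_tp_MR_1q_n$ is a bounded function plus the convolution of $q_n^2$ with a Schwartz function. Hence the functions $p_MR_1q_n$ are equicontinuous in $t$, locally in $x$. The Arzelà–Ascoli theorem and a diagonal argument give the stated convergence.

The limit is a weak solution. All large real $\lambda$ are good for every $q_n$. By (2.2) and (2.3), the corresponding $w_\pm$ converge in $L^3_{\rm loc}$. So (2.6) passes to the limit. ∎

### 5.5 Existence

Let $T<T'<T''<T_*(q_0)$. Let $g_n$ be the mollification of $q_0$ by a nonnegative kernel supported in $[-1/n,1/n]$. Put
$$q_{0,n}=\varphi_0(x/L_n)\,g_n,\qquad L_n=n+\|g_n\|_{L^\infty},$$
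where $\varphi_0\in C_c^\infty$ takes values in $[0,1]$ and equals $1$ near $0$. Then $q_{0,n}\in C_c^\infty$, and $q_{0,n}\to q_0$ in distributions.

Commuting the cutoff with the convolutions gives $|\beta_Nq_{0,n}|\le|\beta_Ng_n|+C/N$ and $|R_Nq_{0,n}|\le|R_Ng_n|+C/N^2$. By Jensen's inequality,
$$A(q_{0,n})\le2A(q_0)+C,\qquad E(q_{0,n};y,M)\le2\sup_{|a|\le1}E(q_0;y+a,M)+CM^{-2}.$$
For large $M$, the supremum is at most $E_{\beta,T''}(q_0;y-1,M)$, which tends to $0$ as $M\to\infty$.

Lemmas 5.2 and 5.3 now produce a Lax solution on $[0,T]$ with datum $q_0$. It satisfies (5.5), with $H$ controlled by $A(q_0)$ and $\sup_yE(q_0;y,1)$. It is unique by Theorem 2(a).

For a weak solution of the Airy equation, $v=R_\lambda q$ solves the same equation. So (2.7) holds with $w=v$ and without the cubic and quartic terms. Then (2.8), (2.9), Section 4 and the necessity and existence arguments above apply with $w$ replaced by $v$. This completes the proof of Theorem 1. ∎

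## 6. Proofs of Theorems 3 and 4

**Proof of Theorem 3(a).** The quantities $A^{1/2}$ and $E_{\beta,T}^{1/2}$ are seminorms, so $\{T_*=\infty\}$ is a vector space. We check the listed classes.

* For $H^{-1}(\mathbb R)$, both quantities are finite by Plancherel's theorem. This covers $L^p$ with $1\le p\le2$. The remaining classes lie in $L^2_{\rm ul}$, so $A<\infty$ for them.
* For $2<p<\infty$, Hölder's inequality gives $N^{-2}\int_y^{y+3TN^2}|\beta_Nq_0|^2dx\le CN^{-4/p}$.
* For periodic data, the interval of integration is covered by $CN^2$ periods, and Parseval's identity applies.
* For $q_0\in B^s$, we have $\|\beta_Nq_0\|_1\le CN^{-s}\|q_0\|_{B^s}$, because the kernel of $\beta_N$ has mean zero.

In the last case we obtain
$$E_{\beta,T}(q_0;y,M)\le CM^{-2s}\|q_0\|_{B^s}^2. \tag{6.1}$$

**Proof of Theorem 3(b).** Let $\mathcal N(q)=\sup_t\|R_1q\|_1+[q]_1$ and $s'=\min(s,1/4)$. By (5.5), (2.9), (5.2) and (6.1), $\mathcal N((1-p_M)q)\le CM^{-s'}$. Bernstein's inequality then gives
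$$\mathcal N\big(\Delta_h(p_{2M}-p_M)q\big)\le C\min(1,M|h|)M^{-s'}.$$
Summing over dyadic $M$ gives (1.2) with exponent $s'$.

Suppose uniform continuity fails. Then there are sequences $q_{0,n},\tilde q_{0,n}$, bounded in $B^s$, with $\|R_1(q_{0,n}-\tilde q_{0,n})\|_1\to0$ and $\mathcal N(q_n-\tilde q_n)\ge c>0$. After translating, a fixed fraction of this norm is attained on $0\le x\le1$.

By (5.5), (6.1) and Lemma 5.3, both sequences of solutions converge locally to Lax solutions along a subsequence. The two limits differ but have the same initial value. This contradicts Theorem 2(a). ∎

**Proof of Theorem 4(a).** Let $S=a(1+x^2)^{3/4}$, $q_0=\cos S$ and $T_0=4/(27a^2)$. Then $S''$ is bounded, and
$$|x|-1\le3T_0S'(x)^2=\frac{x^2}{\sqrt{1+x^2}}\le|x| .$$
Taylor expansion of the phase inside the convolution gives, uniformly in $x$,
$$\beta_Nq_0(x)=\beta(S'(x)/N)\cos S(x)+O(N^{-2}).$$
The error contributes a bounded amount to $E_{\beta,T}$.

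Let $T<T_0$. The main term vanishes unless $3T_0N^2\le|x|\le CN^2$. If such an $x$ lies in $[y,y+3TN^2]$, then $3(T_0-T)N^2\le|y|\le CN^2$. This confines $N$ to a set of bounded $dN/N$-measure, uniformly in $y$. So $\sup_yE_{\beta,T}(q_0;y,1)<\infty$.

Let $T>T_0$. Choose $1<b_1<b_2<T/T_0$, and $\beta\in\mathcal B$ equal to $1$ for $b_1\le\eta^2\le b_2$. The main term equals $\cos S$ on the interval $[3T_0b_1N^2+1,\,3T_0b_2N^2]\subset[0,3TN^2]$. For large $N$, the integral of $\cos^2S$ over this interval is at least $cN^2$. Hence $E_{\beta,T}(q_0;0,1)=\infty$.

**Proof of Theorem 4(b).** Fix $n\ge1$. By the proof of (a), there are a continuous $g$ with $|g|\le1$ and a $\beta\in\mathcal B$ such that $E_{\beta,1/n}(g;0,1)=\infty$.

Write $q_F(x)=F(x,\alpha x)$ and $P(F)=E_{\beta,1/n}(q_F;0,1)^{1/2}$. Truncating the $N$-integral shows that $P$ is a supremum of continuous seminorms on $C(\mathbb T^2;\mathbb R)$.

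The map $x\mapsto(x,\alpha x)\in\mathbb T^2$ is injective. By Tietze's theorem there are $F_j$ with $|F_j|\le1$ and $q_{F_j}=g$ on $[-j,j]$. Then $\beta_Nq_{F_j}\to\beta_Ng$ pointwise, so $P(F_j)\to\infty$ by Fatou's lemma. By the Banach–Steinhaus theorem, $P=\infty$ on a dense $G_\delta$ set.

On this set $T_*\le1/n$. Intersecting over $n$ gives $T_*=0$ on a dense $G_\delta$ set. The final assertion follows from Theorems 1 and 2(b). ∎
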